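\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\C}{\mathbf C}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\Dol}{M_{\mathrm{Dol}}}
\newcommand{\dR}{M_{\mathrm{dR}}}
\newcommand{\Bet}{M_{\mathrm{B}}}
\newcommand{\Him}{\cH^{\mathrm{im}}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\theoremstyle{definition}
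\newtheorem{Definition}{Definition}[section]
\newtheorem{Remark}{Remark}[section]

\begin{document}

\title[Non-abelian Hodge homeomorphism for irregular connections]
{Non-abelian Hodge homeomorphism for irregular singular connections on a smooth projective variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a smooth complex projective variety, a simple normal crossing divisor and a good irregular type, which may be ramified. We prove that the wild non-abelian Hodge correspondence is a homeomorphism between the moduli spaces of polystable filtered Higgs bundles and of polystable filtered connections. The part with purely imaginary Higgs residues is homeomorphic to the whole wild character variety, and the Hitchin map is proper on it. No genericity is assumed. Strictly polystable points and non-semisimple residues are included, and the parabolic weights and the eigenvalues of the residues may vary. In the regular singular case it follows that Simpson's $\R_{>0}$-action is continuous on the whole character variety of a smooth quasi-projective variety.
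\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a smooth connected complex projective variety, $D$ a simple normal crossing divisor on $X$, and $U=X\setminus D$. Fix a rank $r$ and a good irregular type $I$, that is, a list of the polar parts allowed along $D$. Let $\cH(I)$ be the set of isomorphism classes of harmonic bundles on $U$ whose Higgs field has its irregular values in $I$. Let $\Him(I)$ be the subset where the residues of the Higgs field have purely imaginary eigenvalues. Denote by $\Dol$ the set of polystable filtered Higgs bundles with vanishing Chern numbers and irregular values in $I$. Denote by $\dR$ the analogous set of filtered connections with irregular values in $2I$, and by $\Bet$ the set of semisimple Stokes data of type $2I$.

These sets are related by the following result. On curves it was developed by Simpson \cite{Si1}, Sabbah \cite{Sa1} and Biquard--Boalch \cite{BB}, and in general it is due to Mochizuki \cite{Mo1,Mo2}.

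\begin{Theorem}[Wild non-abelian Hodge correspondence]\label{thm:bij}
There are natural bijections
\[
 \Dol\longleftarrow\cH(I)\longrightarrow\dR,\qquad \Him(I)\longrightarrow\Bet .
\]
\end{Theorem}

Theorem \ref{thm:bij} concerns sets. When $D$ is empty, Simpson \cite[II, Theorem 7.18]{Si3} proved that the bijections are homeomorphisms of moduli spaces, and it is this fact that lets one study the topology of a character variety through the Hitchin map. Our main results, Theorem \ref{thm:main} and Theorem \ref{thm:betti}, say that \emph{the three bijections of Theorem \ref{thm:bij} are homeomorphisms for every $(X,D,I)$, and that the Hitchin map is proper on each of these spaces}. We also show that $\Bet$ is homeomorphic, by restriction, to a closed subvariety of the wild character variety of a curve in $X$.

The weights and the residues are not fixed in these theorems. Fixing them gives homeomorphisms between the more familiar moduli spaces with prescribed exponents, singular points included (Theorem \ref{thm:fixed}). For example, the space $\mathcal R(\nu)$ of generalized monodromy data, which Inaba and Saito \cite{IS} use to prove the geometric Painlev\'e property, is homeomorphic to a moduli space of Higgs bundles for all generic non-resonant $\nu$, reducible or not. Letting the exponents vary gives the continuity of the $\R_{>0}$-action on the character variety of $U$ (Theorem \ref{thm:action}).

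Two things have to be proved. The first is that harmonic bundles which converge inside $U$ also converge at infinity: no degree and no parabolic weight is lost along $D$. We deduce this from a curvature estimate which remains uniform when eigenvalues of residues collide, together with the vanishing of the Chern numbers.

The second is that a bounded set of connections, or of Stokes data, has bounded Higgs fields. For empty $D$ this holds because a harmonic metric minimizes energy. Here the energy is infinite, and near a reducible point the harmonic metric may be arbitrarily far from a given reference metric. We compare the two metrics on all exterior powers at once and use a well chosen flat flag. The resulting bound (Proposition \ref{prop:apriori}) does not involve the distance between the metrics, and needs no stability of the limit.

The paper is arranged in the following way. In \S 1 we recall the correspondence and prove two algebraic lemmas. In \S 2 we define the topologies and state the comparison of $\Dol$ with $\dR$. The estimates near $D$ are proved in \S 3 and applied in \S 4 to the convergence of filtered bundles. In \S 5 we bound the Higgs field and complete the proof of the comparison. Stokes data are treated in \S 6, and \S 7 contains the applications.

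On curves, Biquard and Boalch \cite{BB} obtained a diffeomorphism of smooth hyperk\"ahler moduli spaces of stable objects, for unramified irregular types and fixed local data. See \cite{HS} for other structure groups. For regular singularities with nilpotent residues, Bakker, Brunebarbe and Tsimerman \cite{BBT} proved that the correspondence is a continuous bijection, and a homeomorphism on curves. Tran \cite{Tr} showed that it is a homeomorphism in all dimensions in the same setting. The survey \cite{Bak} records the continuity of the $\R_{>0}$-action for unipotent local monodromy, and along single orbits in general. Further continuity results for tame harmonic bundles on curves appear in \cite{Su,GPW}. As far as we know, the homeomorphism was not available for irregular singularities at the singular points of the moduli spaces, even on curves, nor for general residues in dimension at least two, even in the tame case.

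Several of our tools have older forms. Proposition \ref{prop:curv} is a uniform version of Simpson's main estimate \cite{Si1} and of its wild generalization \cite[Chapter 7]{Mo1}. Passing to limits of orthonormal bases of sections is a method of Donaldson and Simpson, and the subharmonicity of norms of flat sections is classical. A much more general boundedness theorem for meromorphic connections than our Lemma \ref{lem:bounded} is proved in \cite{Mo3}. We treat only $GL_r$ and a fixed triple $(X,D,I)$. The spaces $\Dol$ and $\dR$ have real parameters, and we regard them only as topological spaces.

\section{Preliminary}

Put $n=\dim X$, write $D=\bigcup_{j\in\Lambda}D_j$ and fix a very ample line bundle $L$. We write $E(m)=E\otimes L^m$. The letters $C,c$ denote positive constants which may change from line to line. When a sequence indexed by $i$ is considered, they do not depend on $i$.

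At $P\in D$ take coordinates with $D=\{z_1\cdots z_l=0\}$. For a fixed integer $e$, consider the ramified covering given by $\zeta_j^e=z_j$ for $j\le l$ and $\zeta_j=z_j$ for $j>l$. An \emph{irregular type} $I$ assigns to $P$ a finite Galois stable set $I_P$ of germs of meromorphic functions of $\zeta$ with poles along $D$, taken modulo holomorphic functions. For $P'$ near $P$, the set $I_{P'}$ is the image of $I_P$. We always assume that $I$ is \emph{good}. This means that every non-zero element of $I_P$, and every non-zero difference of two elements, is a unit times $\zeta^{-m}$ with $0\neq m\in\Z_{\ge0}^l$, and that the exponents $m$ of the differences are totally ordered. The regular singular case is $I=0$.

A \emph{filtered bundle} $V$ is a locally free $\cO_X(*D)$-module with lattices $\cP_aV$ $(a\in\R^\Lambda)$ which locally have the form
\[
 \cP_aV=\bigoplus_{p=1}^r\cO_X\cdot\prod_jz_j^{-\lfloor a_j-a_{p,j}\rfloor}v_p .
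\]
The $r$ classes $a_{p,j}\in\R/\Z$ are the \emph{weights} along $D_j$. On the ramified covering, the frame $(v_p)$ is given the weights $ea_{p,j}$. With $a\cdot D=\sum a_j[D_j]$, the parabolic Chern character satisfies
\begin{equation}\label{eq:ch}
 \ch(V)\int_{[0,1]^\Lambda}e^{-a\cdot D}\,da=\int_{[0,1]^\Lambda}e^{-a\cdot D}\ch(\cP_aV)\,da
\end{equation}
by \cite{IyS,Ta}. The difference $c_1(\cP_aV)-\ch_1(V)$ is $\sum_jb_j[D_j]$, where $b_j$ is the sum of the representatives in $(a_j-1,a_j]$ of the weights along $D_j$.

Let $\DD$ be a flat $\lambda$-connection on $V$. The pair is \emph{good with irregular values in $I$} if, on the ramified covering, its formal completion at each $P\in D$ is a direct sum of filtered $\lambda$-flat bundles $(V_\fa,\DD_\fa)$, $\fa\in I_P$, with $\DD_\fa-d\fa$ logarithmic on every lattice. Then $\DD(\cP_aV)\subset\cP_aV\otimes\Omega^1_X(MD)$ for an integer $M$ depending only on the pole orders in $I$. An \emph{exponent} along $D_j$ is a pair $(a,\alpha)\in\R\times\C$, where $\alpha$ is an eigenvalue of the residue of the logarithmic part on the graded piece of weight $a$. We denote by $M^\lambda(I)$ the set of isomorphism classes of such pairs of rank $r$ which are $\mu_L$-polystable and satisfy $\ch_1(V)L^{n-1}=\ch_2(V)L^{n-2}=0$. We put $\Dol=M^0(I)$ and $\dR=M^1(2I)$.

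Let $H=(E,\bar\partial,\theta,h)$ be a harmonic bundle on $U$, so that $\nabla=\bar\partial+\partial_h+\theta+\theta^\dagger$ is flat. It belongs to $\cH(I)$ if, on the ramified covering near each $P\in D$, there is a decomposition
\begin{equation}\label{eq:dec}
 (E,\theta)=\bigoplus_{\fa\in I_P}(E_\fa,\theta_\fa),\qquad
 \theta_\fa-d\fa=\sum_{j\le l}f_{\fa,j}\frac{d\zeta_j}{\zeta_j}+\sum_{j>l}f_{\fa,j}\,d\zeta_j ,
\end{equation}
in which the characteristic polynomial of each $f_{\fa,j}$ extends holomorphically across $D$ and, for $j\le l$, is constant on $\{\zeta_j=0\}$. For $\lambda\in\C$, the holomorphic bundle $E^\lambda=(E,\bar\partial+\lambda\theta^\dagger)$ carries the $\lambda$-connection $\lambda\partial_h+\theta$. Let $\cP_aV^\lambda(H)$ be the sheaf of its holomorphic sections of norm $O(\prod|z_j|^{-a_j-\varepsilon})$ for every $\varepsilon>0$.

\begin{Theorem}[{\cite[Theorem 1.1]{Mo2}, \cite[Chapters 7 and 8]{Mo1}}]\label{thm:KH}
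For every $\lambda$, the map $H\mapsto V^\lambda(H)$ is a bijection from $\cH(I)$ to $M^\lambda((1+|\lambda|^2)I)$. The exponents $(a,\alpha)$ of $V^0(H)$ correspond to the exponents
\[
 \bigl(a+2\re(\lambda\bar\alpha),\ \alpha-a\lambda-\bar\alpha\lambda^2\bigr)
\]
of $V^\lambda(H)$.
\end{Theorem}

The metric $\det h$ on $\det E^\lambda$ is flat, so $\ch_1(V^\lambda(H))=0$ in $H^2(X,\R)$ by the Poincar\'e--Lelong formula. The characteristic polynomial of $\theta$ defines the \emph{Hitchin map}
\[
 \chi:\cH(I)\longrightarrow\mathbf B=\bigoplus_{q=1}^rH^0\bigl(X,\Sym^q(\Omega^1_X(MD))\bigr).
\]

\begin{Lemma}\label{lem:curve}
There is a smooth complete intersection curve $Y\subset X$, transversal to $D$, such that $\pi_1(Y\cap U)\to\pi_1(U)$ is surjective and no non-zero element of $\mathbf B$ pulls back to zero on $Y$.
\end{Lemma}

\begin{proof}
For $n=1$ take $Y=X$. Let $n\ge2$, let $F$ be a line bundle and let $X'\in|L^d|$ be general. The kernel of $\Sym^q\Omega^1_X|_{X'}\to\Sym^q\Omega^1_{X'}$ is $\Sym^{q-1}\Omega^1_X|_{X'}(-d)$. For every vector bundle $G$ on $X$ we have $H^0(G(-d))=H^1(G(-d))=0$ when $d\gg0$. Hence
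\[
 H^0(X,F\otimes\Sym^q\Omega^1_X)\longrightarrow H^0(X',F\otimes\Sym^q\Omega^1_{X'})
\]
is injective for $q\le r$ and $d\gg0$. Repeat this $n-1$ times. The assertion on $\pi_1$ is the Lefschetz theorem for quasi-projective varieties \cite[Part II, \S 5.1]{GM}.
\end{proof}

\begin{Lemma}\label{lem:bounded}
Fix $\lambda$.
\begin{enumerate}
\item For $V=V^\lambda(H)$ with $H\in\cH(I)$, and $a\in[0,1]^\Lambda$, the class $c_1(\cP_aV)$ lies in a finite set, and $\ch_2(\cP_aV)L^{n-2}\le C$. The set and the constant do not depend on $H$ or $a$.
\item Suppose that the weights of $V_i=V^\lambda(H_i)$ along each $D_j$ converge, and that no $a_j$ is one of the limits along $D_j$. Then the bundles $\cP_aV_i$ form a bounded family.
\end{enumerate}
\end{Lemma}

\begin{proof}
Since $\ch_1(V)=0$, the integral class $c_1(\cP_aV)$ lies in a bounded subset of $H^2(X,\R)$. If two consecutive Harder--Narasimhan slopes of $\cP_aV$ differ by more than a constant, the corresponding subsheaf $W$ is $\DD$-invariant, because the linear map $W\to(\cP_aV/W)\otimes\Omega^1_X(MD)$ must vanish. Invariant subsheaves have degree at most $C$ by semistability. Hence $\mu_{\max}(\cP_aV)\le C$, and then also $\mu_{\min}(\cP_aV)\ge-C$. Bogomolov's inequality in the form \cite[Theorem 5.1]{La} bounds $\ch_2(\cP_aV)L^{n-2}$ from above. This proves (1).

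For (2) we may assume $a\in(0,1)^\Lambda$. By (\ref{eq:ch}), the integral of $\ch_2(\cP_bV_i)L^{n-2}$ over $b\in[0,1]^\Lambda$ is bounded. The integrand is at most $C$, and for large $i$ it is constant on a fixed neighborhood of $a$. So $\ch_2(\cP_aV_i)L^{n-2}\ge-C$. Reflexive sheaves of rank $r$ with given $c_1$, with $\mu_{\max}$ bounded above and with $\ch_2L^{n-2}$ bounded below form a bounded family \cite[Theorem 4.4]{La}.
\end{proof}

\section{Moduli spaces of harmonic bundles and of filtered $\lambda$-flat bundles}

A harmonic bundle with a unitary frame at a base point is the same as a representation of $\pi_1(U)$ together with an equivariant pluriharmonic map from the universal covering to $GL_r/U(r)$, sending the base point to the origin. Such pairs form a metrizable space under convergence of the representations and $C^\infty$ convergence of the maps on compact sets. We give $\cH(I)$ the topology of the quotient by the compact group $U(r)$, which is again metrizable. If $H_i\to H$, the bundles can be identified isometrically over an exhaustion of $U$ by compact sets so that $\bar\partial_i$ and $\theta_i$ converge. We fix such identifications.

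\begin{Definition}\label{def:conv}
A \emph{family} over a $\C$-scheme $S$ of finite type is a system of vector bundles $\cE_a$ $(a\in\R^\Lambda)$ on $X\times S$ with the following data. There are compatible maps $\cE_a\to\cE_b$ for $a\le b$, which identify $\cE_b$ with $\cE_a(D_j)$ when $b-a$ is the $j$-th unit vector. The system is right continuous and jumps only at finitely many values of each $a_j$ modulo $\Z$. It carries a relative flat $\lambda$-connection with poles along $D$.

A sequence $V_i$ in $M^\lambda(I)$ \emph{converges} to $V\in M^\lambda(I)$ if the following two conditions hold.
\begin{enumerate}
\item The weights of $V_i$ along each $D_j$ converge to those of $V$.
\item Let $V_i^\flat$ be obtained from $V_i$ by moving each weight to the nearby weight of $V$. Then $V$ and the $V_i^\flat$ for large $i$ are the fibres of one family at points $s$ and $s_i$ of $S(\C)$ with $s_i\to s$.
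\end{enumerate}
A subset of $M^\lambda(I)$ is closed if it contains the limits of its convergent sequences.
\end{Definition}

\begin{Remark}
When the weights are fixed we have $V_i^\flat=V_i$, and this is the usual notion of convergence in a coarse moduli space. Indeed, in a quotient by a reductive group, a convergent sequence has a subsequence which lifts to a convergent sequence of points with closed orbits, whose limit also has a closed orbit \cite{Ne}. So for the moduli spaces on curves constructed by geometric invariant theory, as in \cite{Yo,IS}, we recover the classical topology.
\end{Remark}

\begin{Theorem}\label{thm:main}
The Hitchin map $\chi:\cH(I)\to\mathbf B$ is continuous and proper, and the bijections
\[
 V^0:\cH(I)\longrightarrow\Dol,\qquad V^1:\cH(I)\longrightarrow\dR
\]
are homeomorphisms.
\end{Theorem}

The proof is completed at the end of \S 5. We begin with an argument of Langton's type.

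\begin{Lemma}\label{lem:unique}
A sequence in $M^\lambda(I)$ has at most one limit.
\end{Lemma}

\begin{proof}
Let $V_i$ converge to $V$ and to $V'$, using families over $S$ and $S'$. Then $V$ and $V'$ have the same weights, so the $V_i^\flat$ are the same in both cases. The pairs of points with isomorphic fibres form a constructible subset of $S\times S'$, and its closure contains the pair of limit points. Hence there are families $\cV,\cV'$ over a discrete valuation ring, with special fibres $V,V'$ and isomorphic generic fibres. If $t$ is a uniformizer, we may assume that $t^k\cV'\subset\cV\subset\cV'$ for some $k$.

Consider systems of coherent sheaves on $X$ as in Definition \ref{def:conv}, not necessarily locally free, modulo systems supported in codimension two. They form an abelian category, on which (\ref{eq:ch}) defines an additive degree. The semistable objects of degree zero form an abelian subcategory $\mathcal A$, closed under extensions, whose objects have finite length. Both $V$ and $V'$ are semisimple objects of $\mathcal A$. Therefore $\cV/t^k\cV$ and $\cV'/t^k\cV'$ lie in $\mathcal A$, and so does the cokernel $T=\cV'/\cV$ of the map between them. The exact sequence
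\[
 0\longrightarrow\ker(t|_T)\longrightarrow V\longrightarrow V'\longrightarrow\coker(t|_T)\longrightarrow0
\]
shows that $V$ and $V'$ have the same simple factors. So they are isomorphic outside codimension two. The isomorphism extends because the lattices are locally free.
\end{proof}

\section{Uniform estimates near the divisor}

Throughout this section, $H_i$ is a sequence in $\cH(I)$ such that $\chi(H_i)$ is bounded. We use two standard facts.
\begin{itemize}
\item[(A)] (Ahlfors' lemma.) If $\Delta u\ge ce^{cu}-C$ on the unit disc, then $u$ is bounded above on the disc of radius $1/2$, in terms of $c$ and $C$.
\item[(B)] If the eigenvalues of an $r\times r$ matrix $g$ are bounded, then $|[g,g^\dagger]|\ge c|g|^2-C$.
\end{itemize}

\begin{Lemma}\label{lem:spectral}
Every $P\in D$ has a neighborhood, independent of $i$, on which the decomposition (\ref{eq:dec}) of $H_i$ exists and the eigenvalues of all $f_{\fa,j}$ are bounded by $C$.
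\end{Lemma}

\begin{proof}
We may assume that the ranks $r_\fa$ of the summands at $P$ do not depend on $i$. For $s$ in a small ball around $(1,\dots,1,0,\dots,0)\in\C^n$, with $l$ entries equal to $1$, put
\[
 \xi_s=\sum_{j\le l}s_j\zeta_j\partial_{\zeta_j}+\sum_{j>l}s_j\partial_{\zeta_j}.
\]
Since $I$ is good, there is a fixed closed polydisc on which each $\xi_s(\fa-\fb)$ with $\fa\ne\fb$ is a unit times $\zeta^{-m}$, $m\neq0$. Consider the polynomial in $t$
\[
 F_\fa(t,\zeta)=\det\bigl(t+\xi_s\fa-\theta_i(\xi_s)\bigr)\prod_{\fb\ne\fa}\bigl(\xi_s(\fa-\fb)\bigr)^{-r_\fb}.
\]
Its coefficients are meromorphic on the polydisc, with poles at most along $D$. By (\ref{eq:dec}) they are bounded near $P$, so they have no poles at all. They are bounded by $C$ on the distinguished boundary, because $\chi(H_i)$ is bounded, and hence on the whole polydisc. Moreover $F_\fa(t,0)$ is monic of degree $r_\fa$.

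By Rouch\'e's theorem there are a number $R$ and a smaller polydisc, independent of $i$ and $s$, over which $F_\fa$ has exactly $r_\fa$ zeros in $|t|<R$. After shrinking again, the discs of radius $R$ around the points $\xi_s\fa$ are disjoint, and they contain all eigenvalues of $\theta_i(\xi_s)$. The resulting decomposition is independent of $s$ by continuity. The $\xi_s$ span the logarithmic tangent bundle, which gives the bound.
\end{proof}

\begin{Proposition}\label{prop:proper}
The map $\chi$ is continuous and proper, and $\Him(I)$ is closed in $\cH(I)$.
\end{Proposition}

\begin{proof}
Continuity holds because $\mathbf B$ has finite dimension and its elements are determined on any open set. On a disc in $U$, with $\theta_i=f\,dz$, the Hitchin equation gives $\Delta\log|f|^2\ge|[f,f^\dagger]|^2/|f|^2$. By (A) and (B), the $\theta_i$ are uniformly bounded on compact sets (cf.\ \cite[Lemma 2.7]{Si2}). So the monodromies are bounded and the pluriharmonic maps are uniformly Lipschitz on compact sets. By elliptic regularity, a subsequence converges to a harmonic bundle $H$ on $U$.

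By Lemma \ref{lem:spectral} and Montel's theorem, the decompositions (\ref{eq:dec}) pass to the limit, and the characteristic polynomials of the $f_{\fa,j}$ converge across $D$. Hence $H\in\cH(I)$, and the eigenvalues of the residues converge.
\end{proof}

\begin{Proposition}\label{prop:curv}
Let $P$ be a smooth point of $D$, with $D=\{z_1=0\}$ near $P$, and fix $\lambda$. There is a neighborhood of $P$ in which the curvature of $(E_i^\lambda,h_i)$ on every disc $\{z_2,\dots,z_n\text{ constant}\}$ is at most $C|z_1|^{-2}(\log|z_1|)^{-2}$.
\end{Proposition}

\begin{proof}
Put $w=-\log\zeta_1=x+\sqrt{-1}y$, and write $\theta_i=f\,dw$ on such a disc. The curvature is $(1+|\lambda|^2)[f,f^\dagger]$ up to sign, so we must prove $|[f,f^\dagger]|\le Cx^{-2}$. By Lemma \ref{lem:spectral}, each eigenvalue of $f$ has the form
\[
 \partial_w\fa+\alpha+O(e^{-x/r}),
\]
where $\alpha$ runs over at most $r$ numbers of modulus at most $C$. For $\fa\ne\fb$, the function $|\partial_w(\fa-\fb)|$ is comparable to $e^{mx}$ for some $m\ge1$.

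Fix $w_0$ with large real part $x_0$. Rescale the disc $|w-w_0|<x_0/2$ to the unit disc. This multiplies $f$ by $x_0/2$, and we keep the letters $w$ and $f$. It suffices to bound $[f,f^\dagger]$ at the center. By the pigeonhole principle there is $\rho\in[1,C]$ such that the numbers $x_0\alpha/2$ fall into groups of diameter at most $\rho$ at mutual distances at least $100\rho$. Choosing one number in each group, we get holomorphic functions $\nu_1,\dots,\nu_s$ on the unit disc with the following properties.
\begin{itemize}
\item Every eigenvalue of $f$ is within $2\rho$ of some $\nu_\kappa$, and $|\nu_\kappa-\nu_{\kappa'}|\ge100\rho$ for $\kappa\ne\kappa'$.
\item Each difference $\nu_\kappa-\nu_{\kappa'}$ is either a constant of modulus at most $Cx_0$, or is comparable to $x_0e^{mx}$ with $m\ge1$.
\end{itemize}
Let $\pi_\kappa$ be the corresponding spectral projectors, and put $g=f-\sum\nu_\kappa\pi_\kappa$.

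Write $\Delta=\partial_w\partial_{\bar w}$. Let $F$ be a holomorphic subbundle preserved by $f$, with second fundamental form $\sigma_F$, and let $B_F:F^\perp\to F$ be the off-diagonal block of $f$. For a holomorphic generator $s_F$ of $\det F$, the Hitchin equation gives
\[
 \Delta\log|s_F|^2=|\sigma_F|^2+|B_F|^2 .
\]
For $J\subset\{1,\dots,s\}$, let $F$ be the image and $F'$ the kernel of $\Pi_J=\sum_{\kappa\in J}\pi_\kappa$. Then $F'$ is the graph of a map $Z_J:F^\perp\to F$. Put
\[
 \beta_J=\log\frac{|s_F|^2|s_{F'}|^2}{|s_F\wedge s_{F'}|^2}=\log\det(1+Z_J^\dagger Z_J).
\]
Since $\det E$ is flat, we have
\begin{equation}\label{eq:beta}
 \Delta\beta_J\ge|\sigma_F|^2+|B_F|^2,\qquad \beta_J\le|Z_J|^2\le e^{\beta_J}-1,\qquad|\Pi_J-\Pi_J^\dagger|\le2|Z_J|.
\end{equation}

\emph{Step 1: $\pi_\kappa$ and $g$ are bounded on the disc of radius $1/2$.}
Let $F_\kappa$ be the image of $\Pi_{\{1,\dots,\kappa\}}$, and put $\beta=\sum_\kappa\beta_{\{1,\dots,\kappa\}}$. Let $g_\kappa$ be the endomorphism $f-\nu_\kappa$ of $F_\kappa/F_{\kappa-1}$, with the induced metric. This subquotient satisfies the Hitchin equation up to an error which is quadratic in the forms $\sigma$ and $B$ of the flag. By (\ref{eq:beta}) the error is $O(\Delta\beta)$. So for some constant $K$,
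\[
 \Delta\log|g_\kappa|^2\ge|[g_\kappa,g_\kappa^\dagger]|^2/|g_\kappa|^2-K\Delta\beta .
\]
Put $\gamma=1+\sum|g_\kappa|^2$. The Laplacian of the logarithm of a sum is at least the weighted mean of the Laplacians of the logarithms of its terms. Together with (B), this gives $\Delta\log\gamma\ge c\gamma-C-K\Delta\beta$. Therefore $u=\log\gamma+(K+1)\beta$ satisfies
\[
 \Delta u\ge cN^2-C,\qquad\text{where } N^2=\gamma+\sum_\kappa|B_{F_\kappa}|^2 .
\]
In an orthonormal basis which is adapted to the flag and makes $f$ triangular, the strictly triangular part of $f$ has norm at most $CN$. So the resolvent of $f$ on the circle of radius $10\rho$ around $\nu_\kappa$ is $O(N^{r-1})$, and so is $\pi_\kappa$. It follows that $u\le C(1+\log N)$, and hence $\Delta u\ge ce^{cu}-C$. By (A), both $\gamma$ and $\beta$ are bounded on the disc of radius $1/2$. This proves Step 1.

\emph{Step 2: the projectors are almost orthogonal.}
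Take a spanning tree of minimal length for the points $\nu_\kappa(0)\in\C$. For an edge $\epsilon$, let $G_\epsilon$ be its length and $J=J_\epsilon$ the set of vertices which it separates from $\nu_1(0)$. By minimality, $|\nu_\kappa-\nu_{\kappa'}|\ge G_\epsilon$ at the center whenever $\kappa\in J$ and $\kappa'\notin J$. These differences remain at least $cG_\epsilon$ on the disc of radius $r_\epsilon$, where $r_\epsilon=1/2$ if the difference along $\epsilon$ is constant, and $r_\epsilon=2/x_0$ otherwise. In both cases $r_\epsilon G_\epsilon\ge cG_\epsilon^{1/2}$.

Let $f_{11},f_{22}$ be the diagonal blocks of $f$ on $F\oplus F^\perp$. The invariance of the graph of $Z_J$ reads $B_F=Z_Jf_{22}-f_{11}Z_J$. By Step 1, the operator $Z\mapsto Zf_{22}-f_{11}Z$ is conjugate, by a bounded map with bounded inverse, to a direct sum of operators $\nu_{\kappa'}-\nu_\kappa+A$. Here $A$ is bounded and its eigenvalues have modulus at most $4\rho$. Hence $|Z_J|\le C|B_F|/G_\epsilon$, and (\ref{eq:beta}) gives $\Delta\beta_J\ge cG_\epsilon^2\beta_J$ on the disc of radius $r_\epsilon$. Since $\beta_J$ is bounded, comparison with the radial solution gives $\beta_J(0)\le Ce^{-cr_\epsilon G_\epsilon}$. Thus
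\begin{equation}\label{eq:orth}
 G_\epsilon^2\,|\Pi_{J_\epsilon}-\Pi_{J_\epsilon}^\dagger|\le C\quad\text{at the center.}
\end{equation}

\emph{Step 3.} We have $f=\nu_1+\sum_\epsilon\delta_\epsilon\Pi_{J_\epsilon}+g$, where $\delta_\epsilon$ is the difference along $\epsilon$, so that $|\delta_\epsilon(0)|=G_\epsilon$. All terms commute. If $\Pi$ is one of the projectors and $A$ is another one or $g$, then $[\Pi,A^\dagger]=[\Pi-\Pi^\dagger,A^\dagger]$. Expand $[f,f^\dagger]$, and in each term apply this identity, or its adjoint, to the longer edge. By (\ref{eq:orth}) and Step 1, every term is bounded at the center.
\end{proof}

\begin{Lemma}\label{lem:sections}
There is a compact set $K_1\subset U$ with the following property. Fix $\lambda$, $a$ and $m$, and let $\|\cdot\|$ be the $L^2$ norm on $K_1$. Then all $\sigma\in H^0(X,\cP_aV^\lambda(H_i)(m))$ satisfy $\sup_K|\sigma|\le C_K\|\sigma\|$ for each compact $K\subset U$. Near each smooth point of $D$ lying on $D_j$ they satisfy
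\[
 |\sigma|\le C\|\sigma\|\,|z_j|^{-a_j}(-\log|z_j|)^C .
\]
\end{Lemma}

\begin{proof}
Cover $D$ by finitely many coordinate polydiscs of radius $1/4$, whose coordinates extend to radius $1$, and trivialize $L$ on them. Let $K_0\subset U$ be a compact set which contains the complement of these polydiscs and the tori of radius $1/3$. Let $K_1$ be a compact neighborhood of $K_0$. The curvature is uniformly bounded on compact sets, so $\sup_{K_0}|\sigma|\le C\|\sigma\|$.

Consider a disc in the direction $z_j$ which meets $D$ only at its center, and put $x=-\log|z_j|$. By Proposition \ref{prop:curv}, the function $\log|\sigma|-a_jx-C\log x$ is subharmonic on the punctured disc. It is at most $\varepsilon x+O(1)$ for every $\varepsilon>0$, so it is bounded by its maximum on $|z_j|=1/3$. The constant is uniform when the other coordinates stay in a compact set away from the other components of $D$. On discs which do not meet $D$, the curvature bound gives an ordinary maximum principle up to a constant. Applying these estimates in each variable in turn proves both assertions.
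\end{proof}

\section{Convergence of the filtered bundles}

\begin{Proposition}\label{prop:conv}
Let $H_i\to H$ in $\cH(I)$ and fix $\lambda$. After passing to a subsequence, $V_i=V^\lambda(H_i)$ converges to $V=V^\lambda(H)$. Moreover, if no $a_j$ is a weight of $V$, then near each point of $X$ there are frames of $\cP_aV_i$ which converge, off $D$, to a frame of $\cP_aV$.
\end{Proposition}

\begin{proof}
We pass to subsequences freely. Assume that the weights of $V_i$ along $D_j$ converge to a multiset $W_j$. Call $a$ \emph{admissible} if $a_j\notin W_j$ for all $j$. Modulo $\Z^\Lambda$, the admissible $a$ form finitely many open boxes. For $a,a'$ in the same box we have $\cP_aV_i=\cP_{a'}V_i$ when $i$ is large.

\emph{Step 1: a subsheaf of $\cP_aV$.}
Let $a$ be admissible and put $E_i=\cP_aV_i$. By Lemma \ref{lem:bounded}, we may assume that the $E_i$ have the same Hilbert polynomial and are $m_0$-regular for one $m_0$. For $m\ge m_0$, choose a basis of $\Gamma_{i,m}=H^0(E_i(m))$ which is orthonormal for $\|\cdot\|$. By Lemma \ref{lem:sections}, we may assume that these bases converge on $U$. The limits are orthonormal. They have the growth of sections of $\cP_aV(m)$ at the smooth points of $D$, so they are global sections by Hartogs' theorem. Let $\Gamma_m$ be their span.

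Every limit of a bounded sequence $\sigma_i\in\Gamma_{i,m}$ lies in $\Gamma_m$. Hence $\bigoplus\Gamma_m$ is a graded submodule of $\bigoplus H^0(\cP_aV(m))$ over $\Sym H^0(L)$. It defines a subsheaf $\cG_a\subset\cP_aV$ with the same Hilbert polynomial as $E_i$, and $\cG_a$ depends only on the box of $a$.

Fix $m\gg0$. The multiplication maps $\Gamma_{i,m}\otimes\Sym^kH^0(L)\to\Gamma_{i,m+k}$ converge to the corresponding map for $\Gamma$. All these maps are surjective, so their kernels converge. This means that the points $E_i$ of the Quot scheme converge to the point $\cG_a$. In particular $\ch(E_i)=\ch(\cG_a)$ in $H^*(X,\R)$ for large $i$. Put $T_a=\cP_aV/\cG_a$.

\emph{Step 2: for almost all $a$, the support of $T_a$ has codimension at least three.}
By (\ref{eq:ch}) and the vanishing of the Chern numbers, the class
\begin{equation}\label{eq:diff}
 \int_{[0,1]^\Lambda}e^{-a\cdot D}\bigl(\ch(\cP_aV)-\ch(\cP_aV_i)\bigr)\,da
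\end{equation}
has zero part of degree one, and its part of degree two has zero product with $L^{n-2}$. For admissible $a$, the difference in (\ref{eq:diff}) equals $\ch(T_a)$ when $i$ is large.

By Lemma \ref{lem:bounded}(1), we may use dominated convergence in degree one. This gives $\int c_1(T_a)\,da=0$. Since $T_a$ is a torsion sheaf, its support has codimension at least two for almost all $a$. In degree two, the terms involving $c_1$ now tend to zero. The remaining integrand $(\ch_2(\cP_aV)-\ch_2(\cP_aV_i))L^{n-2}$ is bounded below by Lemma \ref{lem:bounded}(1). Fatou's lemma gives $\int\ch_2(T_a)L^{n-2}\,da\le0$. As $\ch_2(T_a)$ is the class of the codimension two cycle of $T_a$, Step 2 follows.

\emph{Step 3: $T_a=0$.}
Take $a$ as in Step 2, and suppose that $T_a$ has non-empty support of dimension $d$. Let $X'$ be the intersection of $d$ general members of $|L|$. Then $X'$ is smooth of dimension at least three, and
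\[
 0\longrightarrow\cG_a|_{X'}\longrightarrow\cP_aV|_{X'}\longrightarrow T_a|_{X'}\longrightarrow0
\]
is exact, with $T_a|_{X'}$ non-zero of finite length. The restriction of the universal quotient to $X'$ is flat near the point $\cG_a$ of the Quot scheme.

For $k\gg0$, the cohomology of $\cP_aV|_{X'}(-k)$ and of all $E_i|_{X'}(-k)$ vanishes in degrees at most two, by Serre duality and boundedness. So $\cG_a|_{X'}(-k)$ has $h^0=h^2=0$ and $h^1>0$. By cohomology and base change, $h^1$ is then constant near this point of the Quot scheme. This contradicts $h^1(E_i|_{X'}(-k))=0$.

Thus $\cP_aV=\cG_a$ for almost all $a$ in each box, and hence for all $a$ in the box by monotonicity. So the weights of $V$ lie in the $W_j$. Their multiplicities can be read from the degrees of the lattices, so they are exactly the $W_j$.

\emph{Step 4: the family.}
Choose one $a$ in each box modulo $\Z^\Lambda$, and let $S_0$ be the product of the open subsets of the corresponding Quot schemes where the quotient is locally free. The maps between the lattices and the $\lambda$-connections with poles bounded by $MD$, subject to the conditions of Definition \ref{def:conv}, are represented by a scheme $S$ which is affine and of finite type over $S_0$. The objects $V_i^\flat$ and $V$ give points $s_i$ and $s$ of $S$, and their images in $S_0$ converge.

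Coordinates on $S$ over $S_0$ are given by linear maps between spaces of sections. A map of lattices induces such a map directly. A $\lambda$-connection $\DD$ on a lattice $E$ is described by the maps
\[
 H^0(E(m))\longrightarrow H^0(E(m+m'+1)),\qquad\sigma\longmapsto\ell^{m+1}\DD_\xi(\sigma/\ell^m).
\]
Here $0\ne\ell\in H^0(L)$, and $\xi$ runs over finitely many generating sections of $T_X(-MD)(m')$. In our bases, the matrices of all these maps are given by inner products on $K_1$, so they converge. Hence $s_i\to s$.

Finally, at a given point of $X$, some $r$ of the basis sections of $\cP_aV(m)$ form a frame. The corresponding sections of $\cP_aV_i(m)$ form a frame on a fixed neighborhood for large $i$, because $s_i\to s$.
\end{proof}

\section{A bound for the Higgs field in terms of the connection}

Let $k$ be a Hermitian metric on a flat bundle over an open subset of $\C$, with real coordinates $x,y$. Write $\nabla=\nabla^u+\psi$, where $\nabla^u$ is unitary and $\psi=\psi_xdx+\psi_ydy$ is self-adjoint. The \emph{tension} of $k$ is $\tau(k)=\nabla^u_x\psi_x+\nabla^u_y\psi_y$. The metric of a harmonic bundle has $\psi=\theta+\theta^\dagger$ and $\tau=0$.

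A flat section $v\ne0$ satisfies $\nabla^uv=-\psi v$. Differentiating $|v|^2$ twice gives
\begin{equation}\label{eq:flat}
\begin{split}
 d\log|v|^2&=-2\langle\psi v,v\rangle/|v|^2,\\
 (\partial_x^2+\partial_y^2)\log|v|^2&=\bigl(4|(\psi v)^\perp|^2-2\langle\tau v,v\rangle\bigr)/|v|^2,
\end{split}
\end{equation}
where $\perp$ denotes the component orthogonal to $v$. Near a puncture $z=0$ we always use the coordinate $x+\sqrt{-1}y=-\log z$.

\begin{Proposition}\label{prop:apriori}
Let $H_i$ be harmonic bundles of rank $r$, with metrics $h_i$, on the complement of a finite set in a compact connected Riemann surface $\Sigma$. Suppose that their flat bundles have Hermitian metrics $k_i$ with the following properties.
\begin{enumerate}
\item[(a)] The forms $\psi(k_i)$ and the tensions $\tau(k_i)$ are uniformly bounded on each compact subset of the punctured surface.
\item[(b)] Near each puncture, $|\tau(k_i)|\le Cx^{-2}$.
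\item[(c)] Near each puncture, $h_i\le C_{i,\varepsilon}e^{\varepsilon x}k_i$ for every $\varepsilon>0$. This constant may depend on $i$.
\end{enumerate}
Then the characteristic polynomials of the $\theta_i$ are uniformly bounded on a disc.
\end{Proposition}

\begin{proof}
We omit the index $i$. For $1\le q\le r$, regard the identity as a flat section of $\Hom\bigl(\bigwedge^q(E,k),\bigwedge^q(E,h)\bigr)$, and let $\varphi_q$ be the logarithm of its squared norm. By (\ref{eq:flat}),
\[
 (\partial_x^2+\partial_y^2)\varphi_q\ge-C|\tau(k)|.
\]
By (b), the function $\varphi_q-C\log x$ is subharmonic near each puncture. By (c), it is bounded above there, and so it extends subharmonically. Hence $dd^c\varphi_q\ge-\mu$ on all of $\Sigma$, for a finite measure $\mu$ which is independent of $i$ and has locally bounded density away from the punctures.

Choose a smooth area form $\omega$ with the same mass as $\mu$, and a function $G$ with $dd^cG=\mu-\omega$. Then $G$ is locally bounded away from the punctures, and $dd^c(\varphi_q+G)\ge-\omega$. Put $t_q=\sup(\varphi_q+G)$. The Green representation formula gives $\int_\Sigma|\varphi_q+G-t_q|\,\omega\le C$.

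Take concentric coordinate discs $\Delta_1\Subset\Delta_2\Subset\Delta_3$ away from the punctures. We have $\varphi_q\le t_q+C$ on $\Delta_3$. By the integral bound, there is one point $z_0\in\Delta_1$ at which
\[
 \varphi_q(z_0)\ge t_q-C\qquad\text{for all }q .
\]
The numbers $t_q$ may be unbounded, but they will cancel.

Choose a flat frame $e_1,\dots,e_r$ on $\Delta_3$ which at $z_0$ is orthonormal for $k$ and orthogonal for $h$, with decreasing $h$-norms. Put
\[
 b_q=\log|e_1\wedge\dots\wedge e_q|_h^2-t_q .
\]
By (a), the $k$-norms of the $e_p$ are bounded on $\Delta_3$, so $b_q\le C$ there. At $z_0$, the vector $e_1\wedge\dots\wedge e_q$ has the largest $h$-norm in an orthogonal basis of $\bigwedge^qE$, so $b_q(z_0)\ge-C$. By (\ref{eq:flat}), $b_q$ is subharmonic. The Riesz representation now gives
\begin{equation}\label{eq:riesz}
 \int_{\Delta_2}\bigl(|db_q|+(\partial_x^2+\partial_y^2)b_q\bigr)\,dx\,dy\le C .
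\end{equation}

Let $(\psi_{pp'})$ be the matrix of $\psi(h)$ in an $h$-orthonormal frame adapted to the flag defined by $e_1,\dots,e_r$. Then (\ref{eq:flat}) reads
\[
 db_q=-2\sum_{p\le q}\psi_{pp},\qquad(\partial_x^2+\partial_y^2)b_q=4\sum_{p\le q<p'}|\psi_{pp'}|^2 .
\]
These expressions control every entry of $\psi(h)$. So (\ref{eq:riesz}) implies $\int_{\Delta_2}|\theta|_h\le C$. If $\chi_q$ is the $q$-th coefficient of the characteristic polynomial, then $|\chi_q|^{1/q}$ is subharmonic and at most $C|\theta|_h$. By the mean value inequality it is bounded on $\Delta_1$.
\end{proof}

The next two lemmas provide the metrics $k_i$. In both, the irregular values are unramified and lie in a fixed finite set, and $N$ is a fixed large integer.

\begin{Lemma}\label{lem:normal}
Let $d+A_i\,dz$ be good connections on a disc, written in frames of lattices which are compatible with the formal decomposition. Assume that the $z^MA_i$ are holomorphic and uniformly bounded. On a smaller disc there are holomorphic gauge transformations, uniformly bounded together with their inverses, which bring the connections to the form
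\begin{equation}\label{eq:normal}
 d+\bigoplus_\fa\Bigl(d\fa+R_{i,\fa}(z)\frac{dz}z\Bigr)+O(z^N)\,dz ,
\end{equation}
with uniformly bounded coefficients. At $z=0$ the blocks are those of the formal decomposition.
\end{Lemma}

\begin{proof}
Subtract $d\fa_0$ for one irregular value $\fa_0$ which occurs. If another one occurs, the leading coefficient of the remaining matrix is bounded, non-scalar and semisimple, with eigenvalues in a fixed finite set. Its spectral projectors are therefore bounded, and a bounded constant gauge transformation diagonalizes it. The classical splitting lemma removes the off-diagonal blocks order by order, dividing only by differences of these eigenvalues. So each Taylor coefficient of the formal gauge transformation is bounded. Repeat the argument in each block, and truncate at a sufficiently high order.
\end{proof}

\begin{Lemma}\label{lem:model}
Let a connection have the form (\ref{eq:normal}) in a frame $v_1,\dots,v_r$, with every $R_{\fa}(0)$ upper triangular. Let $a_1,\dots,a_r$ be real numbers of modulus at most $C$, non-decreasing within each block, with $|a_p-a_q|\le1-\delta$ for some $\delta>0$. Let $k$ be the metric for which the $v_p$ are orthogonal and $|v_p|=e^{a_px}x^{2p}$. Then $|\tau(k)|\le Cx^{-2}$, with a constant depending only on $\delta$ and the given bounds.
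\end{Lemma}

\begin{proof}
Write the connection as $d+B_xdx+B_ydy$ in the orthonormal frame $v_p/|v_p|$. Then
\[
 \tau=\partial_x\psi_x+\partial_y\psi_y+\tfrac12[B_x,B_x^\dagger]+\tfrac12[B_y,B_y^\dagger].
\]
For $p\ne q$, the $(p,q)$ entry is the original entry multiplied by $e^{(a_p-a_q)x}x^{2(p-q)}$. Within a block, it is $O(x^{-2})$ together with its first derivatives. For $p<q$ this is due to the factor, and for $p>q$ it holds because the entry of $R_\fa$ is $O(e^{-x})$. The entries outside the blocks are $O(e^{-(N-1)x})$.

The $p$-th diagonal entry is a holomorphic $1$-form minus $d(a_px+2p\log x)$, so it contributes $O(x^{-2})$ to the divergence. It is also the sum of $d\fa$, which is scalar on the block, and a bounded term. Hence the commutators are $O(x^{-2})$ as well.
\end{proof}

Let $Y$ be the curve of Lemma \ref{lem:curve}. Fix a finite connected covering $\Sigma\to Y$ whose ramification indices over $D$ are divisible by $e$, so that the irregular values become unramified on $\Sigma$. The pull-back of $\mathbf B$ to any disc in $\Sigma$ is injective. So, to bound $\chi(H_i)$, it suffices to find metrics as in Proposition \ref{prop:apriori} on $\Sigma$.

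\begin{Proposition}\label{prop:dRbound}
If $V_i=V^1(H_i)$ converges in $\dR$, then $\chi(H_i)$ is bounded.
\end{Proposition}

\begin{proof}
It suffices to treat a subsequence of any given subsequence. At a point of $Y\cap D$, take a lattice whose index is not a limit weight. The family gives frames of this lattice in which the connection matrices converge. After a constant unitary change, these frames are adapted to the parabolic flags of the $V_i$.

Pull back to $\Sigma$, and multiply the frame vectors by bounded powers of the local coordinate. We obtain frames of a lattice whose weights lie in an interval of length $1-\delta$, with $\delta>0$ independent of $i$. The hypothesis of Lemma \ref{lem:normal} holds, by the maximum principle and the bound on the pole order. So we may assume the form (\ref{eq:normal}).

The parabolic flag at the origin is compatible with the blocks and is preserved by $R_{i,\fa}(0)$. After a unitary change in each block, $R_{i,\fa}(0)$ is upper triangular and $v_p$ has weight $a_p$, non-decreasing in the block. Define $k_i$ near the punctures by Lemma \ref{lem:model}. Patch it with a smooth metric on the family by a fixed partition of unity. Then (a) and (b) of Proposition \ref{prop:apriori} hold. Condition (c) holds because $|v_p|_{h_i}=O(e^{(a_p+\varepsilon)x})$ by the definition of the filtration.
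\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The assertion on $\chi$ is Proposition \ref{prop:proper}. Let $\lambda$ be $0$ or $1$. By Proposition \ref{prop:conv}, the inverse image under $V^\lambda$ of a closed set is closed.

Conversely, suppose that $V^\lambda(H_i)$ converges to $V^\lambda(H)$. Then $\chi(H_i)$ is bounded. For $\lambda=0$ this holds because the characteristic polynomial varies continuously in a family, and for $\lambda=1$ it is Proposition \ref{prop:dRbound}. So every subsequence of $H_i$ has a further subsequence converging to some $H'\in\cH(I)$. By Proposition \ref{prop:conv} and Lemma \ref{lem:unique}, $V^\lambda(H')=V^\lambda(H)$. Hence $H'=H$ and $H_i\to H$. Thus the image of a closed set is closed.
\end{proof}

\section{Moduli space of Stokes data and the Riemann--Hilbert correspondence}

\subsection{Stokes structures}

Let $\partial\widetilde X$ be the boundary of the real oriented blow-up of $X$ along the components of $D$. We call its points \emph{directions}. At a direction $o$ over $P$, put $\fa\le_o\fb$ for $\fa,\fb\in2I_P$ if $e^{\fb-\fa}$ has moderate growth near $o$. A \emph{Stokes structure of type $2I$} is a local system $\cL$ of rank $r$ on $U$, with a filtration $(\cL_{o,\le\fa})$ at each direction $o$. The filtrations must be locally split: near $o$ there is a decomposition $\cL=\bigoplus\cL_\fa$ such that $\cL_{o',\le\fa}=\bigoplus_{\fb\le_{o'}\fa}\cL_\fb$ for all nearby $o'$. We use the following known results.

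\begin{itemize}
\item[(R1)] Let a good meromorphic flat bundle have irregular values in $2I$. The flat sections $v$ for which $e^\fa v$ has moderate growth near $o$ define a Stokes structure, and this gives an equivalence of abelian categories \cite[Chapter 4]{Mo1}, \cite{Sa2}.
\item[(R2)] The meromorphic flat bundle underlying $V^1(H)$ gives a bijection from $\Him(I)$ to the isomorphism classes of semisimple good meromorphic flat bundles of rank $r$ with irregular values in $2I$ \cite[Chapters 13 and 16]{Mo1}.
\item[(R3)] On a curve, Stokes structures correspond algebraically to Stokes representations. These consist of monodromies, links, formal monodromies and Stokes factors, and they form an affine variety. Its affine quotient by the reductive group of changes of framing is the wild character variety, whose points are the semisimple Stokes structures \cite{Bo1,Bo2,BY1,BY2}.
\end{itemize}

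Call a direction \emph{general} if it lies over a smooth point of $D$ and $\le_o$ is a total order. The general directions form finitely many connected open sets, and the filtration is a locally constant flag on each. The filtration at any direction is the intersection of the filtrations at the nearby general directions. So the Stokes structures framed at the base point form a constructible subset $R_{\mathrm B}$ of the product of $\Hom(\pi_1(U),GL_r)$ with finitely many flag varieties, one for each of these open sets.

We give $\Bet$ the topology of the quotient of the semisimple locus of $R_{\mathrm B}$ by $GL_r$. For $n=1$ this is the wild character variety, taken over all multiplicities of the irregular values. For $I=0$ it is the character variety of $\pi_1(U)$. For the corresponding derived stack see \cite{PT}. By (R1) and (R2) we have the bijection $\Him(I)\to\Bet$ of Theorem \ref{thm:bij}.

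Let $\Bet(Y)$ be the wild character variety of the curve $Y$ of Lemma \ref{lem:curve}. Purely imaginary harmonic bundles restrict to purely imaginary harmonic bundles, so restriction preserves semisimplicity. It defines a continuous map $\Bet\to\Bet(Y)$.

\subsection{The comparison with harmonic bundles}

\begin{Theorem}\label{thm:betti}
The bijection $\Him(I)\to\Bet$ is a homeomorphism. In particular, the Hitchin map is continuous and proper on $\Bet$. The restriction $\Bet\to\Bet(Y)$ is a homeomorphism onto a Zariski closed subset of the affine variety $\Bet(Y)$.
\end{Theorem}

We need three propositions.

\begin{Proposition}\label{prop:inj}
The map $\Bet\to\Bet(Y)$ is injective.
\end{Proposition}

\begin{proof}
An isomorphism between the restrictions of two Stokes structures extends to an isomorphism $\phi$ of local systems on $U$, by Lemma \ref{lem:curve}. Consider the smooth points of $D$ lying on $D_j$ over which $\phi$ preserves the filtrations in all directions. This set is open, by the local splittings. It is closed, because the flags at general directions are locally constant and determine the other filtrations over the same point. It contains $Y\cap D_j$, which is not empty. So $\phi$ preserves the filtrations at all general directions, and hence at all directions. The same holds for $\phi^{-1}$.
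\end{proof}

\begin{Proposition}\label{prop:cont}
The map $\Him(I)\to\Bet$ is continuous.
\end{Proposition}

\begin{proof}
Let $H_i\to H$. The monodromies converge, so it suffices to show that the flag at a general direction $o$ converges along a subsequence. Restrict to a transversal disc containing $o$, and pass to its ramified covering. Use the frames of Proposition \ref{prop:conv} and modify them as in the proof of Proposition \ref{prop:dRbound}. Along a subsequence we get frames converging to a meromorphic frame of $V^1(H)$, in which the connections have the form (\ref{eq:normal}). On the ray in the direction $o$, the flat sections then solve
\[
 \frac{dv}{dx}=\Bigl(-\bigoplus_\fa\partial_x\fa+B_i(x)\Bigr)v ,
\]
where the $B_i$ are uniformly bounded and converge.

Fix $\fa$, and write $v=v'+v''$, where $v'$ consists of the blocks $\fb\le_o\fa$. Since $o$ is general, the real parts of the diagonal terms for $v''$ exceed those for $v'$ by an amount which tends to infinity with $x$. So there is $x_1$, independent of $i$, such that for $x\ge x_1$ the ratio $|v''|/|v'|$ increases whenever it is at least $1$. A solution with $|v''|>|v'|$ at some $x\ge x_1$ therefore grows too fast to lie in $\cL_{o,\le\fa}$. A solution with $|v''|\le|v'|$ for all $x\ge x_1$ is $O(|e^{-\fa}|e^{Cx})$, so it does lie in $\cL_{o,\le\fa}$.

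Thus $\cL_{o,\le\fa}$ is the set of solutions with $|v''|\le|v'|$ on $[x_1,\infty)$, for each $H_i$ and for $H$. This condition passes to the limit, and the dimensions agree. Hence the subspaces converge.
\end{proof}

\begin{Proposition}\label{prop:Bbound}
If the images of $H_i\in\Him(I)$ in $\Bet(Y)$ converge, then $\chi(H_i)$ is bounded.
\end{Proposition}

\begin{proof}
It suffices to treat a subsequence of any given subsequence. By (R3) and \cite{Ne}, we may assume that the restrictions to $Y$ are given by a convergent sequence of Stokes representations. Pull them back to $\Sigma$.

At a puncture, write the formal monodromy on the block $\fa$ as $\exp(-2\pi\sqrt{-1}R_{i,\fa})$. We use a fixed branch of the logarithm whose cut avoids the eigenvalues of the limit. Then the $R_{i,\fa}$ are bounded, and the real parts of their eigenvalues lie in an interval of length $1-\delta$. After a unitary change of basis, they are upper triangular and $a_p=-\re(R_{i,\fa})_{pp}$ is non-decreasing in each block. Give the model connection
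\[
 d+\bigoplus_\fa\bigl(d\fa+R_{i,\fa}\,dz/z\bigr)
\]
the metric of Lemma \ref{lem:model}. By the choice of the $a_p$, a non-zero flat section of the block $\fa$ has norm $|e^{-\fa}|\,x^{O(1)}$ on any sector.

The Stokes representation identifies the flat bundle with the model on each sector between consecutive singular directions. Enlarge these sectors slightly. The identifications still split the Stokes filtration, and on the overlaps they differ by the Stokes factors. The Stokes factors are bounded, and their off-diagonal entries decay exponentially in $1/|z|$ on the overlaps. So the model metrics coming from two adjacent sectors differ by $O(\exp(-ce^x))$, together with their derivatives. Patch them with a partition of unity in $y$. The resulting metric $k_i$ satisfies (b) of Proposition \ref{prop:apriori}. The remaining monodromy data converge, so $k_i$ extends over the rest of the surface in such a way that (a) holds.

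Since $H_i$ is purely imaginary, Theorem \ref{thm:KH} shows that the exponents $(a,\alpha)$ of $V^1(H_i)$ satisfy $a+\re\alpha=0$. On a small sector, the Hukuhara--Turrittin theorem gives frames asymptotic to the formal ones. Using these frames, a flat section lying in $\cL_{o,\le\fa}$ for all directions $o$ of the sector has $h_i$-norm $O(|e^{-\fa}|e^{\varepsilon x})$ for every $\varepsilon>0$. This gives (c), and Proposition \ref{prop:apriori} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:betti}]
By Propositions \ref{prop:inj} and \ref{prop:cont}, the composite
\[
 \Him(I)\longrightarrow\Bet\longrightarrow\Bet(Y)
\]
is continuous and injective. By Propositions \ref{prop:Bbound} and \ref{prop:proper} it is proper, so it is a closed embedding. The first arrow is a continuous bijection and the second is continuous. Hence both are homeomorphisms onto their images.

A Stokes structure and its semisimplification have the same image in $\Bet(Y)$. So the image of $\Bet$ is the image of the constructible set $R_{\mathrm B}$ under an algebraic map. Being constructible and closed in the classical topology, it is Zariski closed.
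\end{proof}

\section{Fixed exponents and the scaling action}

For each $j$, let $K_j$ be a finite subset of $(\R/\Z)\times\C$. Let $\Dol(K)\subset\Dol$ consist of the objects whose exponents along $D_j$ lie in $K_j$. Let $\dR(K)\subset\dR$ consist of those whose exponents along $D_j$ have the form
\[
 (a+2\re\alpha,\ \alpha-\bar\alpha-a),\qquad(a\bmod\Z,\alpha)\in K_j .
\]

\begin{Theorem}\label{thm:fixed}
The subspaces $\Dol(K)$ and $\dR(K)$ are closed, and they are homeomorphic to each other. The Hitchin map is proper on them. If every $\alpha$ occurring in $K$ is purely imaginary, they are homeomorphic to the closed subvariety of $\Bet$ where the formal monodromy around each $D_j$ has its eigenvalues among the numbers
\[
 \exp\bigl(2\pi\sqrt{-1}\,a+4\pi\im\alpha\bigr),\qquad(a,\alpha)\in K_j .
\]
\end{Theorem}

\begin{proof}
By Theorems \ref{thm:KH}, \ref{thm:main} and \ref{thm:betti}, only closedness remains to be shown. Let $H_i\to H$ with $V^0(H_i)\in\Dol(K)$, and let $(a,\alpha)$ be an exponent of $V^0(H)$ along $D_j$. Apply Proposition \ref{prop:conv} to an arbitrary $\lambda\in\C$. It gives $(a',\alpha')\in K_j$ with
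\[
 a-a'+2\re\bigl(\lambda(\bar\alpha-\bar\alpha')\bigr)\in\Z .
\]
If $(a,\alpha)\notin K_j$, the set of $\lambda$ satisfying one of these conditions has measure zero. This is a contradiction.
\end{proof}

\begin{Remark}
Let $n=1$. For generic non-resonant $\nu$, the space $\mathcal R(\nu)$ of \cite[\S 5]{IS} is an open and closed part of one of the subvarieties in Theorem \ref{thm:fixed}. The geometric Painlev\'e property rests on the fact that such spaces form a local system over the admissible deformations of the curve and of an unramified irregular type \cite{Bo1}. By Theorem \ref{thm:fixed}, the homeomorphism type of $\Dol(K)$, for purely imaginary $K$, is therefore constant under these deformations, also when it is singular.
\end{Remark}

Now let $I=0$, so that $\Bet$ is the $GL_r$-character variety of $\pi_1(U)$, with no condition on the local monodromy. Multiplying the Higgs field by $t\in\C^\times$ defines an action on $\Dol$. The subgroup $\R_{>0}$ preserves the purely imaginary locus, and so acts on $\Bet$.

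\begin{Theorem}\label{thm:action}
The actions of $\C^\times$ on $\Dol$ and of $\R_{>0}$ on $\Bet$ are jointly continuous. The set $\chi^{-1}(0)\subset\Bet$ of local systems with nilpotent Higgs field is compact, and its inclusion in $\Bet$ induces an isomorphism on \v Cech cohomology.
\end{Theorem}

\begin{proof}
If $t_i\to t$ and $(V_i,\theta_i)\to(V,\theta)$, then $(V_i,t_i\theta_i)\to(V,t\theta)$, as one sees by replacing the base $S$ of the family with $S\times\C^\times$. The continuity now follows from Theorems \ref{thm:main} and \ref{thm:betti}.

Choose norms on the summands of $\mathbf B$, and put $N=\sum_q\|\chi_q\|^{1/q}$. This function on $\Bet$ is continuous and proper, and $N(t\cdot b)=tN(b)$ for $t>0$. So the action gives a deformation retraction of $\Bet$ onto the compact set $\{N\le\varepsilon\}$ for every $\varepsilon>0$. The intersection of these sets is $\chi^{-1}(0)$, and the continuity of \v Cech cohomology gives the last assertion.
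\end{proof}

\end{document}
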